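# Finite generation of the homology of the Johnson filtration in a stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $k$th integral homology group of the Johnson kernel is finitely generated once the genus is at least $2k+2$. The same holds, in a linear range, for every term of the Johnson filtration and of the lower central series of the Torelli group.

## Introduction

Write $F_{g,r}$ for a compact connected oriented surface of genus $g$ with $r$ boundary circles, and $\Gamma(F)$ for the mapping class group of $F$ relative to its boundary. Throughout, $g\ge3$, and $\Sigma$ is $F_{g,1}$, $F_{g,0}$, or $F_{g,0}$ with a marked point. The action of $\Gamma=\Gamma(\Sigma)$ on $H=H_1(\Sigma;\mathbb Z)$ defines the Torelli group $\mathcal I$:
$$1\longrightarrow \mathcal I\longrightarrow\Gamma\longrightarrow \mathrm{Sp}_{2g}(\mathbb Z)\longrightarrow1 .$$
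We write $\Gamma^1$ and $\mathcal I^1$ for these groups when $\Sigma=F_{g,1}$. They surject onto $\Gamma$ and $\mathcal I$ in the other two cases.

The Torelli group has two standard filtrations. One is the lower central series, $\gamma_1\mathcal I=\mathcal I$ and $\gamma_{c+1}\mathcal I=[\gamma_c\mathcal I,\mathcal I]$. The other is the Johnson filtration. Its term $\mathcal I(c)$ is the kernel of the action of $\Gamma$ on $\pi_1\Sigma/\gamma_{c+1}\pi_1\Sigma$, taken as an outer action if there is no base point. One has $\gamma_c\mathcal I\subseteq\mathcal I(c)$, and $\mathcal K=\mathcal I(2)$ is the Johnson kernel.

For $c\ge2$ these groups have infinite index in $\mathcal I$, and a basic question is whether their homology is finitely generated. We answer it in every degree, for large genus. A group acts *nilpotently* on a module if a power of its augmentation ideal kills the module.

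**Theorem 1.** *Let $c\ge2$, $k\ge1$ and $g\ge 2(c-1)(k+1)$. For every subgroup $G$ with $\gamma_c\mathcal I\subseteq G\subseteq\mathcal I$, the abelian group $H_k(G;\mathbb Z)$ is finitely generated. If $G$ is normal in $\Gamma$, then a finite index subgroup of $\mathcal I$ acts nilpotently on $H_k(G;\mathbb Z)$.*

In particular this applies to $\mathcal I(c)$, and
$$H_k(\mathcal K;\mathbb Z)\ \text{ is finitely generated for }\ g\ge2k+2 .$$

The proof rests on a vanishing theorem with twisted coefficients. Call a subsurface of the interior of $F_{g,1}$ *full* if it and its complement are both connected.

**Theorem 2.** *Let $j\in\mathcal I^1$ be supported on a full subsurface diffeomorphic to $F_{h,2}$, and let $V$ be a $\Gamma$-module on which $1-j$ acts bijectively. Then*
$$H_k(\Gamma;V)=0\quad\text{for } g\ge(k+1)(h+1).$$

For $k=1$ much is known. Dimca and Papadima [DP] proved that $H_1(\mathcal K;\mathbb Q)$ is finite dimensional for $g\ge4$. The action of $\mathcal I$ on it was studied further in [DHP]. Ershov and He [EH] proved that $\mathcal K$ is finitely generated in large genus. Church, Ershov and Putman [CEP] obtained this for $g\ge4$, and proved that $\gamma_c\mathcal I$ is finitely generated for $c\geq 3$ and $g\ge2c-1$. These results are stronger than the finite generation statement of Theorem 1 for $k=1$.

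For the Torelli group itself, Minahan and Putman [MP] computed $H_2(\mathcal I;\mathbb Q)$ in large genus. Gaifullin [G1] recently proved that $H_k(\mathcal I;\mathbb Z)$ is finitely generated for $k\le g-2$. We know of no earlier finite generation result for $H_k(\mathcal K)$ or $H_k(\mathcal I(c))$ with $k,c\ge2$, even rationally. Some bound on $k$ is needed, since $H_{2g-3}(\mathcal K;\mathbb Z)$ has infinite rank for closed surfaces [G2]. We do not claim that our bound is optimal, and we do not prove finite presentability.

The proof of Theorem 2 takes its method from Boldsen [B]. He treats the removal of a handle as two half steps, each of which is the first differential in the spectral sequence of an arc complex, and he tracks both the genus and the boundary of every cut surface. He also uses the fact that a mapping class supported near the arcs commutes with their stabilizer. There this fact identifies two face maps. Here it shows that a long enough composite of half steps is zero, while the spectral sequences show that the composite is onto. A bounding pair map fits on $F_{1,2}$, which is half a step short of two handles, and this gives the bound $2k+2$. Vanishing lines of a similar kind for braid groups appear in [ES] and [Ma].

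Two other borrowed ideas enter Theorem 1. Section 4.2 adapts Gaifullin's combination of the complex of homologous curves with bounded generation [G1]. For our groups it yields only finite generation over the group ring of a nilpotent group, and Theorem 2 takes us from there down to $\mathbb Z$. The use of Zariski density, and the estimate for supports of commutators, follow [DP], [EH] and [CEP].

## 1 Homology of groups and spectral sequences

Homology has integral coefficients unless others are shown. General facts are taken from [Br].

### 1.1 Spectral sequences of group actions

Let $G$ act on a $d$-connected simplicial complex so that each stabilizer fixes its simplex pointwise, and let $V$ be a $G$-module. There is a spectral sequence converging to zero for $p+q\le d+1$, with
$$E^1_{0,q}=H_q(G;V),\qquad E^1_{p,q}=\bigoplus_{\alpha}H_q(G_\alpha;V)\quad(p\ge1). \tag{1}$$
Here $\alpha$ runs over representatives for the orbits of simplices with $p$ vertices [B, §1.2]. Inspecting the differentials into $E_{0,k}$ gives:

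**Lemma 1.1.** *Suppose $G$ is transitive on vertices, $k\le d+1$, and $E^1_{p,k+1-p}=0$ for all $p\ge2$. Then $H_k(G_\alpha;V)\to H_k(G;V)$ is onto for each vertex $\alpha$.* ∎

**Lemma 1.2.** *Let $G'\to G$ be a homomorphism whose image commutes with $j\in G$. If $1-j$ acts bijectively on $V$, then $H_k(G';V)\to H_k(G;V)$ is zero for all $k$.*

*Proof.* The map $j:V\to V$ is $G'$-equivariant, so $1-j$ induces an automorphism of $H_k(G';V)$. Conjugation by $j$, together with the action of $j$ on $V$, induces the identity on $H_k(G;V)$. Hence the image of $1-j$ maps to zero. ∎

### 1.2 Finiteness conditions

**Lemma 1.3.** *Let $1\to J\to G\to Q\to1$ be exact, with $G$ and $Q$ of type $FP_\infty$. If $H_q(J)$ is a finitely generated abelian group for all $q<k$, then $H_k(J)$ is a finitely generated $\mathbb ZQ$-module.*

*Proof.* First, a $\mathbb ZQ$-module $W$ which is finitely generated over $\mathbb Z$ is of type $FP_\infty$. If $W$ is torsion free, tensor it with a free resolution of $\mathbb Z$ of finite type. If $W$ is finite, pass to a finite index subgroup acting trivially, over which $W$ is a quotient of two lattices. The general case is an extension of these.

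The homology of $J$ is computed by a complex $C_*$ of finitely generated free $\mathbb ZQ$-modules. Consider its cycles and boundaries:
$$0\to B_q\to Z_q\to H_q(J)\to0,\qquad 0\to Z_{q+1}\to C_{q+1}\to B_q\to0 .$$
If two terms of a short exact sequence are of type $FP_\infty$, so is the third. By induction $Z_q$ is of type $FP_\infty$ for $q\le k$. Thus $Z_k$ and $H_k(J)$ are finitely generated. ∎

Let $N$ be a finitely generated nilpotent normal subgroup of a group $P$, with $P/N$ cyclic. Call a $\mathbb ZP$-module *locally $N$-finite* if each of its finitely generated submodules is finitely generated over $\mathbb ZN$.

**Lemma 1.4.** *Submodules, quotients, sums and extensions of locally $N$-finite modules are locally $N$-finite.*

*Proof.* Both $N$ and $P$ are polycyclic, so their group rings are Noetherian [Ha]. The first three claims follow. Given an extension $0\to M'\to M\to M''\to0$ and a finitely generated submodule $L\subseteq M$, the module $L\cap M'$ is finitely generated over $\mathbb ZP$. So $L\cap M'$ and the image of $L$ in $M''$ are both finitely generated over $\mathbb ZN$. ∎

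## 2 Arc complexes and cut surfaces

### 2.1 Definitions and basic properties

Let $F$ be a connected surface of genus $g(F)$, with distinct points $b_0,b_1\in\partial F$. Put $i=1$ if they lie on the same boundary circle and $i=2$ otherwise. A simplex $\alpha$ of the arc complex $C(F;i)$ is an isotopy class of systems of arcs from $b_0$ to $b_1$, with disjoint interiors and connected complement. Let $F_\alpha\subset F$ be the surface cut along $\alpha$.

We use the following facts. The first is due to Harer [H]; see also [W]. The others are in [B, §§2–3].

**Theorem 2.1.**

1. *$C(F;i)$ is $(2g(F)-3+i)$-connected.*
2. *$\Gamma(F)$ is transitive on vertices. The stabilizer of a simplex $\alpha$ fixes it pointwise and is $\Gamma(F_\alpha)$.*
3. *If $\alpha$ consists of $p$ arcs, then $\chi(F_\alpha)=\chi(F)+p$ and $g(F_\alpha)\ge g(F)-p+i-1$.*

When $\alpha$ is a single arc, we call $F_\alpha\subset F$ a *half step of type $i$*. A half step of type 1 lowers the genus by one and splits a boundary circle in two. A half step of type 2 keeps the genus and merges two boundary circles.

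Suppose we perform a half step of type 1, and then merge the two new circles by a half step of type 2. The total effect is to remove a copy of $F_{1,2}$ adjacent to the boundary circle we started from. We call this a *full step*.

If $F$ is a full subsurface of $F_{g,1}$, so is every $F_\alpha$. By the classification of surfaces, diffeomorphic full subsurfaces of $F_{g,1}$ lie in one $\Gamma^1$-orbit.

### 2.2 Size

**Definition 2.2.** The *size* of $F$ is $s(F)=2g(F)$ if $\partial F$ is connected, and $s(F)=2g(F)+1$ otherwise.

**Lemma 2.3.** *If $\alpha$ is a simplex of $C(F;i)$ with $p\ge2$ arcs, then*
$$s(F_\alpha)\ge2g(F)-2p+2i-1 .$$

*Proof.* This is clear if the genus inequality in Theorem 2.1(3) is strict. Suppose it is an equality, and let $r\ge i$ be the number of boundary circles of $F$. Comparing Euler characteristics shows that $F_\alpha$ has $r+p-2i+2\ge2$ boundary circles. So its size is $2(g(F)-p+i-1)+1$. ∎

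## 3 Vanishing with twisted coefficients

### 3.1 The vanishing theorem for surfaces with boundary

Fix $j\in\Gamma^1$ supported on a full copy of $F_{h,2}$, and a $\Gamma^1$-module $V$ on which $1-j$ is bijective. Then $1-j'$ is bijective for every conjugate $j'$ of $j$, and every full copy of $F_{h,2}$ supports such a conjugate. For a subsurface $F$, the group $\Gamma(F)$ acts on $V$ through extension by the identity. Put $w=h+1$.

**Theorem 3.1.** *If $F\subset F_{g,1}$ is full and $s(F)\ge2(k+1)w-1$, then $H_k(\Gamma(F);V)=0$.*

*Proof.* We use induction on $k\ge0$, assuming the theorem for all full subsurfaces in degrees below $k$.

**Surjectivity of the half steps.** Let $F$ be full and let $F_\alpha\subset F$ be a half step of type $i$. We claim that
$$H_k(\Gamma(F_\alpha);V)\longrightarrow H_k(\Gamma(F);V)\quad\text{is onto if }\ g(F)\ge kw+2-i. \tag{2}$$
Consider the spectral sequence (1) for $C(F;i)$. The hypothesis gives $k\le2g(F)-2+i$, so it converges to zero in total degree $k$.

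Let $\beta$ be a simplex with $p$ arcs, where $2\le p\le k+1$, and put $q=k+1-p<k$. By Lemma 2.3,
$$s(F_\beta)\ \ge\ 2kw-2(p-2)-1\ \ge\ 2(k-p+2)w-1\ =\ 2(q+1)w-1 .$$
So $H_q(\Gamma(F_\beta);V)=0$ by induction. Now Lemma 1.1 gives (2).

**The case of disconnected boundary.** Here $g(F)\ge(k+1)w-1=kw+h$. Perform $h$ successive full steps at one boundary circle of $F$, and call the result $F'$. Each half step of type 1 starts from a surface of genus at least $kw+1$. Each half step of type 2 starts from a surface of genus at least $kw$. By (2), the map
$$H_k(\Gamma(F');V)\longrightarrow H_k(\Gamma(F);V) \tag{3}$$
is onto.

The removed part contains a copy $E$ of $F_{h,2}$, lying between the chosen circle and $F'$. Its compl&#101;ment in $F_{g,1}$ is connected, because $F'$ is joined to the complement of $F$ through any other boundary circle of $F$. So $E$ is full and supports a conjugate $j'$ of $j$. This conjugate comes from an element of $\Gamma(F)$ commuting with $\Gamma(F')$. By Lemma 1.2 the map (3) is zero. Hence its target is zero.

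**The case of connected boundary.** Here $g(F)\ge(k+1)w$. One half step of type 1 leads to a surface $F_\alpha$ with two boundary circles and genus at least $(k+1)w-1$. By (2), $H_k(\Gamma(F_\alpha);V)$ maps onto $H_k(\Gamma(F);V)$. It vanishes by the previous case. ∎

### 3.2 The vanishing theorem for closed surfaces

*Proof of Theorem 2.* For $\Sigma=F_{g,1}$, apply Theorem 3.1 to the complement of a boundary collar, which has size $2g$.

For the other cases, let $\Gamma_*$ be the group of the closed surface with a marked point. We use the extensions
$$1\to\mathbb Z\to\Gamma^1\to\Gamma_*\to1,\qquad 1\to\pi_1F_{g,0}\to\Gamma_*\to\Gamma(F_{g,0})\to1 .$$
Write either one as $1\to P\to G\to G'\to1$, and suppose Theorem 2 is known for $G$. We prove it for $G'$ by induction on $k$, for all modules at once.

Let $V$ be a $G'$-module on which $1-j$ is bijective. The groups $H_q(P)$ are free abelian, so $H_q(P;V)=H_q(P)\otimes V$. Moreover $j$ acts trivially on $H_q(P)$: the first extension is central, and for the second we use $j\in\mathcal I^1$. So $1-j$ is bijective on each $H_q(P;V)$.

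By induction, $H_p(G';H_q(P;V))=0$ for $p<k$. The Hochschild–Serre spectral sequence then shows that $H_k(G;V)\to H_k(G';V)$ is onto. Its source is zero. ∎

## 4 Nilpotent quotients of the Torelli group

In this section $J$ is a normal subgroup of $\Gamma$ with $\gamma_c\mathcal I\subseteq J\subseteq\mathcal I$. Put
$$Q=\Gamma/J,\qquad N=\mathcal I/J .$$
Since $\mathcal I$ is finitely generated [J2], $N$ is a finitely generated nilpotent group. The groups $\Gamma$, $N$ and $\mathrm{Sp}_{2g}(\mathbb Z)$ are of type $FP_\infty$, and hence so is $Q$.

### 4.1 Supports of commutators

Write $F_{g,1}$ as a boundary connected sum of $g$ one-holed tori, the $m$th carrying the symplectic pair $a_m,b_m$. Let $E_h$ be the sum of the first $h$ tori and an annulus around $a_{h+1}$. Let $E'_h$ be the sum of a parallel annulus and the tori numbered $h+2,\dots,g$. We choose these full subsurfaces so that $E_h\cap E_h'=\emptyset$ and $E_h\subset E_{h+1}$. Note that $E_h\cong F_{h,2}$.

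Put $L_n=(\gamma_n\mathcal I^1/\gamma_{n+1}\mathcal I^1)\otimes\mathbb Q$. Commutators make $\bigoplus L_n$ a Lie algebra generated by $L_1$, on which $\Gamma^1$ acts through $\mathrm{Sp}_{2g}(\mathbb Z)$. We need three results of Johnson [J1, J2].

- The Johnson homomorphism gives an equivariant isomorphism $L_1\cong\Lambda^3H_{\mathbb Q}$.
- For a subsurface $T$ with one boundary circle, the Torelli classes supported in $T$ span $\Lambda^3H_1(T;\mathbb Q)$.
- A genus one bounding pair map has image $\pm x\wedge u\wedge v$. Here $x$ is the class of its curves, and $u,v$ is a symplectic pair in the genus one piece that they cut off.

It follows that if $E$ is one of the $E_h$ or $E'_h$, then the Torelli classes supported in $E$ span $\Lambda^3H_1(E;\mathbb Q)$. Indeed, write $H_1(E)=U\oplus\mathbb Za_{h+1}$, with $U$ the homology of the tori in $E$. The second result gives $\Lambda^3U_{\mathbb Q}$. The third gives $a_{h+1}\wedge\Lambda^2U_{\mathbb Q}$, because the elements $u\wedge v$ coming from symplectic pairs span $\Lambda^2U_{\mathbb Q}$.

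**Lemma 4.1.** *If $2n\le g$, then $L_n$ is generated as a $\mathbb Q\Gamma^1$-module by classes of elements of $\gamma_n\mathcal I^1$ supported in $E_{2n-1}$.*

*Proof.* The element $a_2\wedge a_1\wedge b_1$ has nonzero components in both irreducible summands of $\Lambda^3H_{\mathbb Q}$, which are not isomorphic. This proves the case $n=1$.

Assume the lemma for $n$, let $2n+2\le g$, and put $h=2n-1$. As a module, $L_{n+1}$ is generated by brackets $[u,v]$, where $u\in L_n$ is supported in $E_h$ and $v$ is a wedge of three basis vectors.

If all three vectors lie in $H_1(E'_h)$, then $v$ is a combination of classes supported away from $E_h$, so $[u,v]=0$.

Otherwise at most two of them have index at least $h+2$. Apply a mapping class supported on the tori $h+2,\dots,g$. It fixes $u$, and we may choose it so that, up to sign, these vectors land in $\{a_{h+2},b_{h+2},a_{h+3}\}$. Then $v\in\Lambda^3H_1(E_{h+2};\mathbb Q)$. So $[u,v]$ is a combination of commutators supported in $E_{h+2}=E_{2n+1}$. ∎

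**Proposition 4.2.** *Suppose $N$ is infinite and $g\ge2(c-1)$. Then there is an element $j\in\mathcal I^1$, supported in $E_h$ for some $h\le2c-3$, with the following properties.*

1. *The $\Gamma$-conjugates of the image of $j$ generate a nontrivial free abelian subgroup $A$ of the centre of $N$.*
2. *Every subspace of $A\otimes\mathbb Q$ invariant under a finite index subgroup of $\Gamma$ is invariant under $\Gamma$.*

*Proof.* Let $n\le c-1$ be maximal such that $\gamma_nN/\gamma_{n+1}N$ is infinite. Then $\gamma_{n+1}N$ is finite. The space $L=(\gamma_nN/\gamma_{n+1}N)\otimes\mathbb Q$ is a nonzero equivariant quotient of $L_n$. By Lemma 4.1, some $j_0\in\gamma_n\mathcal I^1$ supported in $E_{2n-1}$ has nonzero image in $L$.

Choose a torsion free characteristic subgroup $N_0\subseteq N$ of finite index, and let $j$ be a positive power of $j_0$ whose image lies in $N_0$. Then $A\subseteq N_0\cap\gamma_nN$, so
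$$[A,N]\subseteq N_0\cap\gamma_{n+1}N=1 .$$
Thus $A$ is central and torsion free, and it embeds in $L$. This proves (1).

Finally, $L$ is an equivariant quotient of $(\Lambda^3H_{\mathbb Q})^{\otimes n}$. Every finite index subgroup of $\mathrm{Sp}_{2g}(\mathbb Z)$ is Zariski dense in $\mathrm{Sp}_{2g}$. So $L$ is an algebraic representation, and all these subgroups have the same invariant subspaces in it. This proves (2). ∎

### 4.2 Finite generation over the group ring

For a primitive class $x\in H$, let $C_x(\Sigma)$ be the complex of homologous curves. Its vertices are isotopy classes of oriented simple closed curves representing $x$, and its simplices are sets of disjoint such curves.

**Theorem 4.3** (Minahan [Mi]). *The reduced homology of $C_x(F_{g,0})$ vanishes in degrees at most $g-3$.*

The same holds for the other two choices of $\Sigma$. Indeed, $C_x(\Sigma)$ is the preimage of $C_x(F_{g,0})$ under the map that forgets the marked point or boundary. The fibres of this simplicial map are trees [KLS], so it is a homotopy equivalence.

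Let $t_x\in\mathrm{Sp}_{2g}(\mathbb Z)$ be the transvection along $x$.

**Theorem 4.4** (Tavgen [T]). *There are primitive classes $x_1,\dots,x_m$ such that*
$$\mathrm{Sp}_{2g}(\mathbb Z)=\langle t_{x_1}\rangle\langle t_{x_2}\rangle\cdots\langle t_{x_m}\rangle .$$

Tavgen's statement is that $\mathrm{Sp}_{2g}(\mathbb Z)$ is a finite product of root subgroups. The form above follows because a long root subgroup is generated by a transvection, and a short one by a product $t_{u+v}t_u^{-1}t_v^{-1}$ of three commuting transvections.

Let $Q_x\subseteq Q$ be the preimage of $\langle t_x\rangle$. It contains $N$ with cyclic quotient.

**Lemma 4.5.** *For $k\le g-3$, the $\mathbb ZQ_x$-module $H_k(J)$ is locally $N$-finite.*

*Proof.* The curves of a simplex $\sigma$ of $C_x(\Sigma)$ cut $\Sigma$ into cyclically arranged pieces, and at least one piece has positive genus. An element of the stabilizer $J_\sigma$ acts trivially on $H$, so it preserves that piece. It also preserves the orientations of the curves, and therefore fixes each curve.

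The preimage of $\langle t_x\rangle$ in $\Gamma$ acts on $C_x(\Sigma)$ and normalizes $J$. So the equivariant homology spectral sequence
$$E^1_{p,q}=\bigoplus_{\sigma}H_q(J_\sigma)\ \Longrightarrow\ H^J_{p+q}(C_x(\Sigma))$$
is one of $\mathbb ZQ_x$-modules. Here $\sigma$ runs over representatives for the $J$-orbits of $p$-simplices. By Theorem 4.3 the abutment in degree $k$ is $H_k(J)$.

Let $\delta$ be a curve of $\sigma$. The Dehn twist $T_\delta$ fixes $\sigma$ and commutes with $J_\sigma$, so it acts as the identity on the summand $H_q(J_\sigma)$. Its image in $\mathrm{Sp}_{2g}(\mathbb Z)$ generates $\langle t_x\rangle$, so $Q_x=N\langle T_\delta\rangle$. Hence
$$\mathbb ZQ_x\cdot z=\mathbb ZN\cdot z\qquad\text{for } z\in H_q(J_\sigma).$$
Thus every $E^1_{p,q}$ is locally $N$-finite, and Lemma 1.4 finishes the proof. ∎

**Proposition 4.6.** *Let $k\le g-3$, and suppose that $H_q(J)$ is a finitely generated abelian group for $q<k$. Then $H_k(J)$ is finitely generated over $\mathbb ZN$.*

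*Proof.* By Lemma 1.3, $H_k(J)$ is generated over $\mathbb ZQ$ by a finite set. Let $M_{m+1}$ be the $\mathbb ZN$-span of this set. With $x_1,\dots,x_m$ as in Theorem 4.4, define
$$M_l=\mathbb ZQ_{x_l}\cdot M_{l+1},\qquad l=m,\dots,1 .$$
By Lemma 4.5 and descending induction, each $M_l$ is finitely generated over $\mathbb ZN$. Since $Q=Q_{x_1}\cdots Q_{x_m}$, we have $M_1=H_k(J)$. ∎

## 5 Finite generation of the homology

### 5.1 The inductive assumption

Call an $\mathcal I$-module *small* if it is finitely generated over $\mathbb Z$ and a finite index subgroup of $\mathcal I$ acts nilpotently on it. Subquotients and extensions of small modules are small.

Fix $c\ge2$ and $k\ge1$ with $g\ge2(c-1)(k+1)$. Then $k\le g-3$. Let $J$, $Q$ and $N$ be as in Section 4. We prove that $H_k(J)$ is small by induction on $k$, and for fixed $k$ by induction on the Hirsch length of $N$. Degree zero is trivial.

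**Inductive Assumption 5.1.** *Let $J'$ be normal in $\Gamma$ with $\gamma_c\mathcal I\subseteq J'\subseteq\mathcal I$. Then $H_q(J')$ is small if $q<k$. It is also small if $q=k$ and $\mathcal I/J'$ has smaller Hirsch length than $N$.*

Put $M=H_k(J)$. By this assumption and Proposition 4.6, $M$ is finitely generated over $\mathbb ZN$.

**Proposition 5.2.** *If $N$ is infinite, then its centre contains a nontrivial $\Gamma$-invariant free abelian subgroup $B$ which acts nilpotently on $M$.*

*Proof.* Take $j$, $h$ and $A$ from Proposition 4.2. Let $S\subset\mathbb ZA$ be the multiplicative set generated by the elements $1-a$, where $a$ runs over the $\Gamma$-conjugates of the images of $j$ and $j^{-1}$. Consider the left $\Gamma$-module
$$V=\mathbb ZQ\otimes_{\mathbb ZA}S^{-1}\mathbb ZA=\bigoplus_{yA\in Q/A}y\otimes S^{-1}\mathbb ZA .$$
On the summand indexed by $y$, the operator $1-j$ is multiplication by $1-y^{-1}jy\in S$. So it is bijective on $V$.

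We have $(k+1)(h+1)\le(k+1)(2c-2)\le g$, and Theorem 2 gives $H_k(\Gamma;V)=0$. By Shapiro's lemma and flatness of localization, this group is $S^{-1}M$. Hence every element of $M$ is killed by an element of $S$.

Now $M$ is finitely generated over $\mathbb ZN$, and $\mathbb ZA$ is central in $\mathbb ZN$. So a single element of $S$ kills $M$. Thus the annihilator $\mathfrak a\subseteq\mathbb ZA$ of $M$ is a $\Gamma$-invariant ideal which meets $S$.

If $M=0$, take $B=A$. Otherwise let $\mathfrak p_1,\dots,\mathfrak p_r$ be the minimal primes over $\mathfrak a$. They are permuted by $\Gamma$. Define subgroups
$$B_l=\{a\in A\mid 1-a\in\mathfrak p_l\},\qquad l=1,\dots,r .$$
Since $\mathfrak p_l$ is prime and meets $S$, the group $B_l$ contains a conjugate of the image of $j$. It is also invariant under a finite index subgroup of $\Gamma$. By Proposition 4.2(2), the subspace $B_l\otimes\mathbb Q$ is $\Gamma$-invariant. It contains a generator of the $\mathbb Q\Gamma$-module $A\otimes\mathbb Q$, so it is the whole space.

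Therefore $B=B_1\cap\dots\cap B_r$ is a $\Gamma$-invariant subgroup of finite index in $A$. Its augmentation ideal is finitely generated and lies in the radical of $\mathfrak a$. So a power of that ideal kills $M$. ∎

### 5.2 The main theorem

*Proof of Theorem 1.* We first complete the induction.

**The case of finite $N$.** Since $M$ is finitely generated over $\mathbb ZN$, it is finitely generated over $\mathbb Z$. The finite index subgroup $J$ of $\mathcal I$ acts trivially on it. So $M$ is small.

**The case of infinite $N$.** Take $B$ from Proposition 5.2, and let $J'\subseteq\mathcal I$ be its preimage. Then $J'$ is normal in $\Gamma$, and $\mathcal I/J'$ has smaller Hirsch length than $N$. So $H_k(J')$ is small. Consider the spectral sequence of $\mathcal I$-modules
$$E^2_{p,q}=H_p(B;H_q(J))\ \Longrightarrow\ H_{p+q}(J').$$

For $q<k$ the module $H_q(J)$ is small. The group $B$ is free abelian of finite rank, so $E^2_{p,q}$ is finitely generated over $\mathbb Z$. Since $B$ is central in $N$, the group $\mathcal I$ acts on $E^2_{p,q}$ only through the coefficients. Hence $E^2_{p,q}$ is small for $q<k$.

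The term $E^\infty_{0,k}$ is a submodule of $H_k(J')$. The kernel of $E^2_{0,k}\to E^\infty_{0,k}$ has a finite filtration by subquotients of terms with $q<k$. It follows that $E^2_{0,k}=M/\mathfrak bM$ is small, where $\mathfrak b$ is the augmentation ideal of $B$.

Each $\mathfrak b^n$ is generated by finitely many central elements of $\mathbb ZN$. So $\mathfrak b^nM/\mathfrak b^{n+1}M$ is a quotient of a finite sum of copies of the $\mathcal I$-module $M/\mathfrak bM$, and is small. By the choice of $B$, we have $\mathfrak b^nM=0$ for large $n$. Therefore $M$ is small.

This completes the induction, and proves Theorem 1 for subgroups which are normal in $\Gamma$.

**General subgroups.** Let $\gamma_c\mathcal I\subseteq G\subseteq\mathcal I$. We have shown that $H_q(\gamma_c\mathcal I)$ is finitely generated for $q\le k$. The group $G/\gamma_c\mathcal I$ is a subgroup of a finitely generated nilpotent group, so it is of type $FP_\infty$. Hence the groups
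$$H_p\big(G/\gamma_c\mathcal I;\,H_q(\gamma_c\mathcal I)\big),\qquad p+q=k,$$
are finitely generated. By the Hochschild–Serre spectral sequence, so is $H_k(G)$. ∎
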